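\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\cg}{cov.gon}
\DeclareMathOperator{\Ent}{Ent}

\title[Gonality of Siegel modular threefolds]
{On the gonality of Siegel modular threefolds with respect to non-split symplectic groups}
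\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the covering gonality and the degree of irrationality of the Siegel modular threefolds of the non-split symplectic groups $\Gamma(D_1,D_2)$ lie between two absolute constant multiples of the volume. The same order of growth holds for congruence subgroups of the adjoint group whose level is prime to a fixed ramified prime. This is an analogue in rank two of Abramovich's theorem on modular curves.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this paper we determine, up to a constant factor, how far the field of Siegel modular functions of a non-split symplectic group is from a rational function field (Theorem \ref{thm:main}). We first state the result and then describe the steps of its proof.

Take an indefinite quaternion algebra $B$ over $\bQ$ with discriminant $D>1$, and let $U(2;B)$ be the unitary group of the hermitian form $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ on $B^2$. It is a non-split $\bQ$-form of $G=Sp(2;\bR)$. For a maximal order $\fO$, a factorization $D=D_1D_2$ and the two-sided ideal $\fA$ of reduced norm $D_2$, put
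\[ \Gamma(D_1,D_2)=U(2;B)\cap\begin{pmatrix}\fO&\fA^{-1}\\ \fA&\fO\end{pmatrix}. \]
More generally, let $\bG$ be the adjoint group of $U(2;B)$. For a compact open subgroup $\cK\subset\bG(\bA_f)$, let $\Gamma_{\cK}$ be the inverse image in $G$ of $\bG(\bQ)\cap\cK$. The group $\Gamma(D_1,D_2)$ is of this form, with $\cK$ maximal parahoric at every prime.

For an arithmetic subgroup $\Gamma\subset G$, let $X=\Gamma\backslash\fH_2$ be the quotient of the Siegel upper half space, $X^*$ its Satake compactification, and $\lambda$ the ample $\bQ$-line bundle of modular forms of weight one. We call $V=\lambda^3$ the volume. It satisfies $\dim S_k(\Gamma)\sim Vk^3/6$ for large and sufficiently divisible $k$. The dimension formulas of \cite{Has84,Kit11} give, for $\Gamma(D_1,D_2)$,
\[ V=\frac1{1440}\prod_{p\mid D_1}(p-1)(p^2+1)\prod_{p\mid D_2}(p^2-1). \]
The degree of irrationality $\irr(X)$ is the least degree of $\bC(X)$ over a purely transcendental subfield. The covering gonality $\cg(X)$ is the least $d$ such that a general point of $X$ lies on an irreducible curve having a rational function of degree $d$. One has $\cg(X)\le\irr(X)$ (cf.\ \cite{BDELU}). Our main result is as follows.

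\begin{theorem}\label{thm:main}
$(i)$ There are absolute constants $c,C>0$ such that
\[ cV\le\cg(X)\le\irr(X)\le CV \]
for every group $\Gamma(D_1,D_2)$ with $D_1D_2>1$. More generally, this holds for every $B$ and every $\Gamma_{\cK}$ such that $\cK$ contains an Iwahori subgroup at each prime.

$(ii)$ Let $p$ be a prime. The same inequalities hold, with $c$ depending only on $p$, for every $B$ ramified at $p$ and every $\Gamma_{\cK}$ such that $\cK$ contains a maximal parahoric subgroup at $p$. The level at the other primes is arbitrary.

In both cases, every irreducible subvariety $Y\subset X^*$ of positive dimension through a very general point satisfies $\lambda^{\dim Y}\cdot Y\ge cV$.
\end{theorem}

For example, both invariants have exact order $p^2$ for $\Gamma(1,2p)$. They have exact order $N^{10}$ for the principal congruence subgroup of prime level $N$ in a fixed $\Gamma(D_1,D_2)$.

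For modular curves, the linear lower bound is due to Zograf \cite{Zog87} and Abramovich \cite{Abr96}, who combined an inequality of Li and Yau \cite{LY82} with a spectral gap. That argument uses the conformal invariance of energy, which is special to curves. In higher dimension, Borisov \cite{Bor99} proved that all but finitely many subgroups of finite index in $Sp(2;\bZ)$ give threefolds of general type. Brunebarbe \cite[Corollary 7.2]{Bru} proved that every curve in $A_g(N)$ has gonality at least $N/6g$; for $g=2$ this is of order $V^{1/10}$. Agostini, Barros and Lai \cite{ABL1,ABL2} obtained polynomial upper bounds for the irrationality of various orthogonal modular varieties. We know of no lower bound of linear order in the literature for lattices in a simple group of higher rank.

We have two motivations. The first is Kitayama's theorem \cite{Kit} that the graded ring of $\Gamma(1,6)$ is free of rank four over $\bC[E_2,E_4,\chi_{5a},E_6]$. Thus its threefold is a four-sheeted cover of a weighted projective space. Theorem \ref{thm:main} says how many sheets are needed for the other groups, even if arbitrary rational maps are allowed. The second is Donagi's problem \cite[Problem 4.4]{BDELU} of estimating measures of irrationality for moduli spaces.

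We now outline the proof. Let $\rho$ be the distance on $X$ induced by the Kobayashi distance of $\fH_2$, and normalize the invariant measure by $\vol(X)=V$. We call a family $\cF$ of arithmetic subgroups of $G$ \emph{concentrated} if there are $C>0$ and $0<\eta<1$ such that
\begin{equation}\label{eq:conc}
\vol\{x\in X\mid\rho(x,S)>r\}\le Ce^{-(2+\eta)r}V
\end{equation}
for all $\Gamma\in\cF$, all $r\ge0$ and all closed $S\subset X$ with $\vol(S)\ge V/2$. The exponent has to exceed $2$ because a curve has codimension two.

The first step identifies the only possible obstruction to \eqref{eq:conc}. Spectral measures are recalled in subsection \ref{subsec:walk}.

\begin{proposition}\label{prop:entropy}
If $\cF$ is not concentrated, then there are $\Gamma_n\in\cF$ and probability densities $F_n$ on $\Gamma_n\backslash\fH_2$ such that, for each $t\in\bR$, the spectral measure of $F_n^{1/2+it}$ converges weakly to the point mass at $(\frac12+2it,\frac12-2it)$.
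\end{proposition}

The proof uses the Nevo--Zimmer theorem \cite{NZ02}. The idea of applying that theorem to the limit of a random walk on a quotient is borrowed from Fr\k{a}czyk and Gelander \cite{FG23}.

The parameters in Proposition \ref{prop:entropy} are those of the Eisenstein series attached to the constant function on a one-dimensional cusp. For this reason our method does not prove the theorem for split groups. Non-split groups have only point cusps, and the second step shows that their cusp forms cannot produce the obstruction either.

\begin{proposition}\label{prop:nonsplit}
The family in Theorem \ref{thm:main} $(i)$ is concentrated. For each $p$, so is the family in Theorem \ref{thm:main} $(ii)$.
\end{proposition}

The remaining steps apply to any concentrated family $\cF$, with constants depending only on $\cF$. Put $\varphi=-\log\det\mathrm{Im}\,Z$.

\begin{proposition}\label{prop:sublevel}
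There are constants $C_0,C$ with the following property. Let $\Gamma\in\cF$ and $0<\delta\le1/3$. Let $u:X\to[-\infty,\infty)$ be continuous, bounded above and not identically $-\infty$, and suppose that $u+\delta\varphi$ is plurisubharmonic on $\fH_2$. Put $a=C_0\delta$ and $\bar u=a\log\big(V^{-1}\int_Xe^{u/a}\big)$. Then
\[ \vol\{|u-\bar u|>1\}\le C\delta^{2+\eta/2}V. \]
\end{proposition}

Next we turn this bound for a volume into a bound for a degree. Let $H$ be the class of a fibre of $X^*\times\bP^1\to\bP^1$. A point of $X$ is called unramified if $\fH_2\to X$ is a local isomorphism above it.

\begin{proposition}\label{prop:degree}
Let $\Gamma\in\cF$, and let $\Phi(Z,t)\in S_k(\Gamma)[t]$ have degree $N$, with $\Phi(\cdot,t)\ne0$ for every $t\in\bC$. Let $\alpha>0$ be rational, put $\delta=\alpha k$ and $l=\alpha N$, and assume $\delta\le1/3$. Let $\Sigma\subset\fH_2\times\bC$ be the set of points near which $|\Phi|^{-2\alpha}$ is not integrable. Let $Y\subset X^*\times\bP^1$ be the closure of an irreducible component of the image of $\Sigma$, and suppose that $Y$ contains a point $(x,t)$ with $x$ unramified. Then
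\[ \big(\lambda+(l+1)H\big)^{\dim Y}\cdot Y\le C(l+1)\,\delta^{2+\eta/2}V. \]
\end{proposition}

These four propositions are proved in sections \ref{sec:entropy}--\ref{sec:degree}. In section \ref{sec:main} we count dimensions to find a $\Phi$ vanishing to high order along the graph of a pencil on a moving curve. The count gives the exponent $2$ where Proposition \ref{prop:degree} has $2+\eta/2$, and Theorem \ref{thm:main} follows. Auxiliary divisors along moving subvarieties are a standard device, see for example \cite{EKL95}. The constant $c$ is not explicit, since Proposition \ref{prop:entropy} is proved by a limiting argument.

\section{Preliminaries}\label{sec:prelim}

\subsection{Siegel modular threefolds}\label{subsec:threefolds}

By Mumford's proportionality theorem \cite{Mum77}, a single constant multiple of $e^{3\varphi}$ times Lebesgue measure gives $\vol(X)=\lambda^3$ for all $\Gamma$. Let $K\simeq U(2)$ be the stabilizer of $o=i1_2$. We regard functions on $X$ as right $K$-invariant functions on $\Gamma\backslash G$.

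If $\Gamma$ is neat, then $3\lambda$ is the canonical bundle of $X^*$, and it pulls back to the logarithmic canonical bundle of a smooth toroidal compactification \cite[Proposition 3.4]{Mum77}. Hence $X^*$ is log canonical. By Fujino's effective base point free theorem \cite{Fuj09}, there is an absolute integer $\kappa\ge4$ such that $\kappa\lambda$ is base point free for every neat $\Gamma$.

For arbitrary $\Gamma$, passing to a finite quotient gives a log canonical pair $(X^*,\Delta)$ with $K_{X^*}+\Delta=3\lambda$. The coefficients of $\Delta$ have the form $1-1/j$. By \cite[Theorem 1.3]{HMX14}, there is an absolute integer $m_0$ such that $|\lfloor m_0(K_{X^*}+\Delta)\rfloor|$ defines a birational map. Its image has degree at most $(3m_0)^3V$, so a linear projection gives
\begin{equation}\label{eq:upper}
\irr(X)\le(3m_0)^3V.
\end{equation}

\subsection{The Kobayashi distance}\label{subsec:kobayashi}

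We have $\rho(go,g'o)=2\log\|g^{-1}g'\|$, where $\|\cdot\|$ is the operator norm. In the bounded model $\{W={}^tW\mid\|W\|<1\}$ centred at $x$, the distance from $x$ is given by $\|W\|=\tanh(\rho/2)$. The function $\varphi_x=-\log\det(1-W\overline W)$ differs from $\varphi$ by a pluriharmonic function, and
\[ 0\le\varphi_x\le2\rho(x,\cdot). \]
The ball $\cB(x,r)\subset\fH_2$ has volume $O(e^{3r})$. For a $\Gamma$-invariant function $f\ge0$, unfolding gives
\begin{equation}\label{eq:unfold}
\int_X\Big(\int_{\cB(x,r)}f\Big)dx=\vol(\cB(o,r))\int_Xf.
\end{equation}
Write $A^r$ for the open $r$-neighbourhood of $A\subset X$. Applying \eqref{eq:unfold}, with radius $r+1$, to the characteristic function of $A^1$, we get
\begin{equation}\label{eq:nbhd}
\vol(A^r)\le Ce^{3r}\vol(A^1).
\end{equation}

\subsection{Random walks and spherical functions}\label{subsec:walk}

Let $\mu$ be a bi-$K$-invariant probability measure on $G$ with a smooth density of compact support. It is symmetric, and its support generates $G$. Put $Pf(y)=\int f(yg)\,d\mu(g)$. By property (T), there is $\theta<1$, independent of $\Gamma$, such that $P$ has norm at most $\theta$ on the functions of mean zero in $L^2(X)$.

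For a unit vector $w\in\bR^4$, the number $\gamma=\int\log|gw|\,d\mu(g)$ does not depend on $w$. If $g_1,g_2,\dots$ are independent with law $\mu$, then $\log|g_j\cdots g_1w|$ is a sum of $j$ independent identically distributed variables. Taking for $w$ the four basis vectors, we see that
\begin{equation}\label{eq:drift}
j^{-1}\rho(o,g_j\cdots g_1o)\longrightarrow2\gamma\quad\text{in probability.}
\end{equation}

A probability measure $\nu$ on a $G$-space is stationary if $\mu*\nu=\nu$. Its Furstenberg entropy is $\iint r_g\log r_g\,d\nu\,d\mu(g)$, where $r_g=d(g\nu)/d\nu$. The quotients of $G$ by its maximal parabolic subgroups are $\bP^3(\bR)$ and the Lagrangian Grassmannian. Their stationary measures are the $K$-invariant ones, for which $r_g=|g^{-1}w|^{-4}$ and $r_g=|g^{-1}(w\wedge w')|^{-3}$ respectively. So their entropies are $4\gamma$ and $3\int\log|g(w\wedge w')|\,d\mu(g)$.

If $\mu$ is supported near $K\,\mathrm{diag}(e^s,e^s,e^{-s},e^{-s})K$, these entropies are $4s+O(1)$ and $6s+O(1)$. \emph{We fix $\mu$ so that the first is positive and the second is strictly larger.}

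\begin{lemma}\label{lem:NZ}
An ergodic stationary measure which is not invariant has entropy at least $4\gamma$. If equality holds, then $r_g(z)=|g^{-1}w(z)|^{-4}$ for almost all $(g,z)$, where $w(z)$ is uniformly distributed on $\bP^3(\bR)$.
\end{lemma}

\begin{proof}
The group $G$ is simple of real rank two. By \cite[Theorem 1]{NZ02}, the space therefore has a measurable equivariant map to the quotient of $G$ by a proper parabolic subgroup, which we may take to be maximal. The conditional expectation of $r_g$ is the corresponding derivative on that quotient. Jensen's inequality gives the bound. In the case of equality the quotient is $\bP^3(\bR)$, and $r_g$ is pulled back from it for $\mu$-almost all $g$. The cocycle identity extends this to almost all $g\in G$.
\end{proof}

An irreducible unitary representation of $G$ with a $K$-fixed vector factors through $SO(3,2)^0$. It is a constituent of a principal series induced from $|\cdot|^{a_1}\otimes|\cdot|^{a_2}$. We call $(a_1,a_2)$, taken up to order and signs, its parameter. The trivial representation has parameter $(\frac32,\frac12)$, and
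\begin{equation}\label{eq:spherical}
g\longmapsto\int_{\bP^3(\bR)}|g^{-1}w|^{-2-4it}\,dw
\end{equation}
is the spherical function with parameter $(\frac12+2it,\frac12-2it)$.

The matrix coefficient of a $K$-fixed unit vector in a unitary representation is the integral of spherical functions against a unique probability measure, its spectral measure. If such coefficients converge pointwise to another one, then the spectral measures converge weakly.

\subsection{Automorphic representations}\label{subsec:automorphic}

The group $\bG$ is the special orthogonal group of a quinary space of Witt index one. Up to conjugacy, its only proper Levi subgroup over $\bQ$, or over $\bQ_p$ for $p\mid D$, is $GL(1)\times PB^{\times}$.

We use Arthur's classification \cite{Art13}, as extended to $\bG$ by Ishimoto \cite{Ish24}. The results assumed in \cite{Art13} have been supplied in the preprints \cite{AGIKMS} and \cite{HD26}. The following facts are needed only in section \ref{sec:nonsplit}.

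\smallskip
(A1) The discrete spectrum of $\bG$ is a sum of near equivalence classes $L^2_\psi$ \cite{Ish24}. Here $\psi=\boxplus\,\sigma_i[d_i]$ is a discrete Arthur parameter of $SO(5)$, and the standard partial $L$-function of any $\pi\subset L^2_\psi$ is that of $\psi$. There are three cases:
\begin{itemize}
\item $\psi$ is generic, that is, all $d_i=1$;
\item $\psi$ has a summand $\chi[2]$ or $\chi[4]$, where $\chi$ is a character with $\chi^2=1$;
\item $\psi=\sigma[2]$, where $\sigma$ is a self-dual cuspidal representation of $GL(2)$ whose central character $\omega_\sigma$ is quadratic and non-trivial.
\end{itemize}

(A2) If $\psi$ is generic, then $\pi_v$ lies in the packet of $\psi_v$ for every $v$ \cite{Ish24}. The exponents of $\psi_v$ have real part at most $\frac12-\frac1{17}$ in absolute value \cite{MS04}.

(A3) The parameter $\psi=\sigma[2]$ does not come from a proper Levi subgroup or a proper elliptic endoscopic group. So the stabilized trace formula and the stable multiplicity formula (\cite[Theorem 4.1.2]{Art13}, \cite[\S5]{Ish24}) give
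\[ \mathrm{tr}\,(f\mid L^2_\psi)=\pm\prod_vf_v^*(\psi_v). \]
Here $f_v^*$ is the transfer of $f_v$ to the split group, and $f_v^*(\psi_v)$ is Arthur's stable character. If $\psi_v$ factors through a Levi subgroup, this character is induced from that subgroup.

(A4) The doubling $\gamma$-factors $\gamma(s,\pi_v)$ of Lapid and Rallis \cite{LR05} give the functional equation of the standard partial $L$-function of a cuspidal $\pi$. They are multiplicative on subquotients of parabolically induced representations. For a character $\epsilon\circ\mathrm{Nrd}$ of $PB_p^\times$, the factor is $\gamma(s+\frac12,\epsilon)\gamma(s-\frac12,\epsilon)$.

\subsection{Plurisubharmonic functions}\label{subsec:psh}

We use three standard results. Let $\Omega\subset\bC^n$ be pseudoconvex, and let $\Psi$ be plurisubharmonic on $\Omega$.

\smallskip
(P1) Let $\beta$ be a $\bar\partial$-closed $(0,1)$-form with $i\bar\beta\wedge\beta\le h\cdot i\partial\bar\partial\Psi$, where $h\ge0$ is locally bounded and $\int he^{-\Psi}<\infty$. Then $\bar\partial s=\beta$ has a solution with $\int|s|^2e^{-\Psi}\le\int he^{-\Psi}$ (H\"ormander's estimate, see \cite{Dem82}).

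(P2) If $e^{-\Psi}$ is integrable near $z_0$, then there is a holomorphic $f$ with $f(z_0)=1$ and $\int|f|^2e^{-\Psi}(1+|z|^2)^{-3n}<\infty$ \cite[Theorem 4.4.4]{Hor90}.

(P3) On a connected domain, the negative plurisubharmonic functions whose maximum on a fixed compact ball is $-1$ form a bounded set in $L^3_{\mathrm{loc}}$ \cite[Theorems 3.2.12 and 4.1.8]{Hor94}.

\smallskip
On $\fH_2\times\bC$ we integrate against the invariant measure times Lebesgue measure in $t$. With this convention, the weight required to be plurisubharmonic in (P1) and (P2) is $\Psi-3\varphi$.

\section{Proof of Proposition \ref{prop:entropy}}\label{sec:entropy}

We start a random walk from a small set whose neighbourhoods grow slowly, and we look at its density near a typical point.

\begin{lemma}\label{lem:slow}
If $\cF$ is not concentrated, then for each $n\ge2$ there are $\Gamma\in\cF$ and an open set $A\subset X$ with
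\[ 0<\vol(A)\le e^{-n^2}V,\qquad\vol(A^n)\le e^{2n+1}\vol(A). \]
\end{lemma}

\begin{proof}
Suppose that this fails for some $n$. Given $S$ as in \eqref{eq:conc}, put $A_r=\{\rho(\cdot,S)>r\}$. Since $\mu$ has compact support, $\langle P^j1_S,1_{A_r}\rangle=0$ for $r\ge Cj$. The spectral gap then gives $\vol(A_r)\le2\theta^{2j}V$. Hence $\vol(A_r)\le e^{-n^2}V$ for $r\ge r_0$, where $r_0$ depends only on $n$.

Since $(A_{r+n})^n\subset A_r$, we obtain $\vol(A_{r+n})\le e^{-2n-1}\vol(A_r)$ for $r\ge r_0$. This gives \eqref{eq:conc} with $\eta=1/n$, a contradiction.
\end{proof}

For a bounded probability density $f$ on $X$, put $\Ent(f)=-\int f\log f$ and
\[ I(f)=\Ent(Pf)-\Ent(f)=\iint f(yg)\log\frac{f(yg)}{Pf(y)}\,d\mu(g)\,dy. \]
The functional $I$ is non-negative, and it is convex by the joint convexity of relative entropy.

Take $A$ as in Lemma \ref{lem:slow} and put $f_i=P^i1_A/\vol(A)$. By \eqref{eq:drift}, we can choose $j\sim n/(2\gamma)$ so that $f_{j+1}$ has mass $1-o(1)$ on $A^n$ as $n\to\infty$. The densities $f_0,\dots,f_{j+1}$ vanish outside $A^{Cn}$, whose volume is at most $e^{C'n}\vol(A)$ by \eqref{eq:nbhd}. Dividing the support into $A^n$ and its complement, we find
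\[ \Ent(f_{j+1})\le\log\vol(A^n)+o(n)\le\Ent(f_0)+2n+o(n). \]
We define $F_n=j^{-1}(f_1+\dots+f_j)$. Then
\begin{equation}\label{eq:Fn}
I(F_n)\le4\gamma+o(1),\qquad\|PF_n-F_n\|_1\to0,\qquad\vol\{F_n>0\}/V\to0.
\end{equation}

Choose $y\in\Gamma\backslash G$ with density $F_n$, and let $\nu_n$ be the law of the function
\[ \xi_y(g)=F_n(yg)/F_n(y) \]
in the space $C(G)$. The density $F_n$ is the image of a probability density under the smoothing operator $P$. So on each compact set the $C^1$-norm of $\xi_y$ has bounded expectation. Hence the $\nu_n$ are tight, and we pass to a subsequence converging to a probability measure $\nu$.

By \eqref{eq:Fn}, $\nu$ is carried by the functions $\xi\ge0$ with $P\xi=\xi$ and $\xi(1)=1$. Such functions are everywhere positive. The group $G$ acts on them by $(g\xi)(h)=\xi(g^{-1}h)/\xi(g^{-1})$.

\begin{lemma}\label{lem:limit}
The measure $\nu$ is the law of $g\mapsto|g^{-1}w|^{-4}$, where $w$ is uniformly distributed on $\bP^3(\bR)$. Moreover, for $g\in G$ and $t\in\bR$,
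\begin{equation}\label{eq:coefficient}
\int F_n(yg)^{1/2+it}F_n(y)^{1/2-it}\,dy\longrightarrow\int\xi(g)^{1/2+it}\,d\nu(\xi).
\end{equation}
\end{lemma}

\begin{proof}
The left side of \eqref{eq:coefficient} is $\int\xi(g)^{1/2+it}d\nu_n$. The integrand is continuous and bounded in $L^2(\nu_n)$, which proves \eqref{eq:coefficient}.

Let $\Theta\ge0$ be bounded and continuous on $C(G)$. Substituting $yg$ for $y$ and passing to the limit, we get
\[ \int\Theta\,d\nu\ge\int\xi(g)\,\Theta(g^{-1}\xi)\,d\nu(\xi). \]
In particular, the $P$-harmonic function $g\mapsto\int\xi(g)\,d\nu$ is at most $1$. It equals $1$ at the identity, so it is identically $1$. The two measures compared above thus have the same mass, and they are equal. This means that $d(g\nu)/d\nu=\xi(g)$. Hence $\nu$ is stationary, and almost all of its ergodic components have the same Radon--Nikodym derivative.

The functional $J(\xi)=P(\xi\log\xi)(1)-P\xi(1)\log P\xi(1)$ is continuous and non-negative on the functions $\xi\ge0$, and $\int J\,d\nu_n\le I(F_n)$. By \eqref{eq:Fn}, the entropy of $\nu$ is at most $4\gamma$.

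The only possible invariant component is the point mass at the constant function $\mathbf 1$. By \eqref{eq:coefficient} with $t=0$, we have for every $i\ge1$
\[ \nu\{\mathbf 1\}\le\lim_n\langle P^iF_n^{1/2},F_n^{1/2}\rangle\le\theta^i+\limsup_n\frac{\vol\{F_n>0\}}V=\theta^i. \]
So this component does not occur. By Lemma \ref{lem:NZ}, almost every component has entropy exactly $4\gamma$. The equality case of that lemma and the continuity of $\xi$ prove the first assertion.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:entropy}.}
By Lemma \ref{lem:limit}, the matrix coefficient of $F_n^{1/2+it}$ converges pointwise to the spherical function \eqref{eq:spherical}. \qed

\section{Proof of Proposition \ref{prop:nonsplit}}\label{sec:nonsplit}

Let $\mathcal U$ be the open set of parameters such that
\[ |\mathrm{Re}\,a_i|>\tfrac12-\tfrac1{17},\qquad\mathrm{Im}\,a_i\ne0\qquad(i=1,2). \]
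It contains $(\frac12+2it,\frac12-2it)$ for every real $t\ne0$.

For $p\mid D$, the building of $\bG(\bQ_p)$ is a tree with valencies $p+1$ and $p^2+1$. An Iwahori subgroup is contained in two maximal parahoric subgroups, with these indices. We denote the corresponding averaging operators by $e$ and $e'$, in either order.

\begin{lemma}\label{lem:soudry}
The part of the $K$-fixed spectrum of $L^2(\bG(\bQ)\backslash\bG(\bA))$ lying in $\mathcal U$ comes from cuspidal representations $\pi$ with $\psi=\sigma[2]$. If such a $\pi$ has an Iwahori fixed vector at $p$, then $\omega_\sigma$ is unramified at $p$. If in addition $p\mid D$, then $e'e=0$ on $\pi_p$.
\end{lemma}

\begin{proof}
By Langlands' decomposition, the non-cuspidal spectrum consists of constituents of representations induced from $GL(1)\times PB^\times$. The exponent on $GL(1)$ is purely imaginary in the continuous spectrum and real in the residual spectrum. It is one of the $\pm a_i$, so the parameter is not in $\mathcal U$.

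Let $\pi\subset L^2_\psi$ be cuspidal, with a $K$-fixed vector and parameter in $\mathcal U$. Suppose that $\psi$ is generic. By (A2), $\pi_\infty$ is a constituent of a representation induced from an essentially square integrable representation of the Levi subgroup attached to $\psi_\infty$. The $K$-fixed vector forces this Levi subgroup to be the split torus. Then the $\pm a_i$ are the exponents of $\psi_\infty$, contrary to the bound in (A2). So $\psi$ is not generic.

We next compare the functional equations for $\pi$ and $\psi$. For a sufficiently large finite set $S$ of places,
\[ \prod_{v\in S}\gamma(s,\pi_v)/\gamma(s,\psi_v)=1. \]
The divisor of the factor at a prime $p$ is supported on finitely many progressions with difference $2\pi i/\log p$. Two such progressions for different primes have at most one common point, and the divisor at $\infty$ has bounded imaginary part. Hence each factor separately has no zeros or poles.

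At $\infty$, the function $\gamma(s,\pi_\infty)$ has no real zeros, because $\mathrm{Im}\,a_i\ne0$. A summand $\chi[d]$ would give $\gamma(s,\psi_\infty)$ infinitely many negative real zeros. These cannot all be cancelled, since archimedean $\gamma$-factors have no poles far to the left. Therefore $\psi=\sigma[2]$.

At a prime $p$, an unramified character $\chi$ contributes a zero at $p^s=\chi(p)$ and a pole at $p^s=p\chi(p)$. The other irreducible representations of the Weil group contribute nothing. So the divisor of $\gamma(s,\psi_p)$ determines the multiset of unramified characters in the semisimplified Weil parameter of $\sigma_p|\cdot|^{1/2}\boxplus\sigma_p|\cdot|^{-1/2}$. If $\pi_p$ has an Iwahori fixed vector, it is a subquotient of an unramified principal series. By (A4), the multiset then has four elements. Hence $\omega_\sigma$ is unramified at $p$.

Now let $p\mid D$. If $\omega_{\sigma,p}=1$, then the orthogonal parameter of $\sigma_p$ is of the form $\chi\oplus\chi^{-1}$, and $\psi_p$ factors through the Levi subgroup $GL(2)$ of $SO(5)$. This Levi subgroup does not transfer to $\bG$ over $\bQ_p$. Hence the stable orbital integrals of every $f_p^*$ vanish at its regular elements, and $f_p^*(\psi_p)=0$. By (A3) we would have $L^2_\psi=0$. Consequently $\omega_{\sigma,p}(p)=-1$. Since $\sigma_p$ is self-dual, the values at $p$ of the four characters above are $\pm p^{1/2}$ and $\pm p^{-1/2}$.

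Write $\pi_p$ as a subquotient of the representation induced from the unramified character $\chi\otimes(\epsilon\circ\mathrm{Nrd})$, where $\epsilon^2=1$. By (A4), the same four values are $\chi(p)^{\pm1}$ and $\epsilon(p)p^{\pm1/2}$. Hence $z=\chi(p)\epsilon(p)$ equals $-p^{\pm1/2}$. The image of $e$ in this induced representation is a line. By the usual formula for spherical functions on a biregular tree, $ee'e$ acts on it by
\[ \frac{p+p^2+p^{3/2}(z+z^{-1})}{(p+1)(p^2+1)}. \]
(The trivial representation has $z=p^{\pm3/2}$.) For our $z$ this is zero. As $\pi_p$ is unitary, $e'e=0$ on $\pi_p$.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:nonsplit}.}
The threefold $X$ is a connected component of $\bG(\bQ)\backslash\bG(\bA)/K\cK$, and we extend functions on it by zero. Suppose that the family is not concentrated, and take $F_n$ as in Proposition \ref{prop:entropy}.

In case $(i)$ there is no spectrum in $\mathcal U$. Indeed, by Lemma \ref{lem:soudry} such spectrum would give a non-trivial quadratic character of $\bQ$ unramified at every prime. This contradicts Proposition \ref{prop:entropy} with $t=1$.

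In case $(ii)$, let $e$ correspond to the maximal parahoric subgroup contained in $\cK$. By Proposition \ref{prop:entropy} and Lemma \ref{lem:soudry}, $\|e'F_n^{1/2+ij}\|_2\to0$ for every integer $j\ne0$. Fix an integer $J\ge1$, and for $\vartheta\in\bR$ put
\[ f_{n,\vartheta}=\sum_{|j|<J}\Big(1-\frac{|j|}J\Big)\exp(ij\vartheta)\,F_n^{1/2+ij}. \]
Then $\|e'f_{n,\vartheta}\|_2\le1+o(1)$, uniformly in $\vartheta$.

On the other hand, $f_{n,\vartheta}\ge0$ by the positivity of the Fej\'er kernel. It is also Iwahori invariant, so $e'f_{n,\vartheta}\ge f_{n,\vartheta}/(p^2+1)$ pointwise. The mean of $\|f_{n,\vartheta}\|_2^2$ over $\vartheta$ is $\sum(1-|j|/J)^2\ge J/2$. Hence $J/2\le(p^2+1)^2$, which is false for large $J$. \qed

\section{Proof of Proposition \ref{prop:sublevel}}\label{sec:sublevel}

We bound $u$ from above by the spectral gap, and then from below by Harnack's inequality and \eqref{eq:conc}. Choose $s_0$ with $\vol\{u>s_0\}\le V/2\le\vol\{u\ge s_0\}$.

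\begin{lemma}\label{lem:median}
For a suitable absolute constant $C_0\ge1$, we have $\bar u\le s_0+C\delta$.
\end{lemma}

\begin{proof}
In the bounded model centred at $x$, the orbits of the stabilizer of $x$ are invariant under $W\mapsto e^{i\vartheta}W$. Since $u+\delta\varphi_x$ is plurisubharmonic, we get $u\le Pu+C\delta$.

Let $s\ge s_0$ and $v=\max(u-s,0)$. Then $\|v\|_2^2\le\langle Pv,v\rangle+C\delta\|v\|_1$. Since $v$ vanishes on at least half of $X$, we also have $\langle Pv,v\rangle\le\frac{1+\theta}2\|v\|_2^2$. For large $C_0$, it follows that $\|v\|_2\le\frac a2\vol\{u>s\}^{1/2}$, and hence
\[ \vol\{u>s+a\}\le\tfrac14\vol\{u>s\}. \]
Summing over $s=s_0+ja$ gives $\int_Xe^{(u-s_0)/a}\le CV$.
\end{proof}

\begin{lemma}\label{lem:harnack}
Let $v\le0$ be plurisubharmonic on $\cB(x,r+5)$, and let $\rho(x,y)\le r$. Then $\int_{\cB(x,1)}|v|^3\le C\big(e^r|v(y)|\big)^3$.
\end{lemma}

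\begin{proof}
Let $-b$ be the maximum of $v$ on the closure of $\cB(x,1)$. By (P3), the integral is at most $Cb^3$. It remains to show that $b\le Ce^r|v(y)|$, and we may assume $\rho(x,y)>1$.

In the bounded model centred at $x$, let $W$ represent $y$, and restrict $v$ to the disc $\zeta\mapsto\zeta W/\|W\|$. Put $r_1=\tanh\frac12$ and $r_2=\tanh\frac{r+5}2$. The maximum principle on $r_1<|\zeta|<r_2$ gives
\[ |v(y)|\ge b\,\frac{\log(r_2/\tanh\frac r2)}{\log(r_2/r_1)}\ge C^{-1}e^{-r}b. \qedhere \]
\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:sublevel}.}
By definition $\int_Xe^{(u-\bar u)/a}=V$. Thus $\vol\{u>\bar u+1\}\le e^{-1/a}V\le C\delta^3V$.

Put $L=\log(1/\delta)\ge1$. Call $x$ good if $u\le\bar u+6aL$ on $\cB(x,L+5)$, and bad otherwise. The mean value inequality for $\exp((u+\delta\varphi_z)/a)$ gives $e^{u(z)/a}\le C\int_{\cB(z,1)}e^{u/a}$. At a bad point we therefore have
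\[ \int_{\cB(x,L+6)}e^{(u-\bar u)/a}\ge C^{-1}e^{6L}. \]
By \eqref{eq:unfold}, the bad points have volume at most $Ce^{-3L}V=C\delta^3V$.

Put $S=\{u\ge s_0\}$ and $r(x)=\rho(x,S)$. Let $x$ be good, with $r(x)\le L$. The function
\[ v=u-\bar u-6aL+\delta(\varphi_x-12L) \]
is plurisubharmonic and non-positive on $\cB(x,L+5)$. By Lemma \ref{lem:median}, $|v|\le C\delta L$ at a nearest point of the inverse image of $S$. Also $|v|>1$ wherever $u<\bar u-1$. So Lemma \ref{lem:harnack} gives
\[ \vol\big(\cB(x,1)\cap\{u<\bar u-1\}\big)\le C\min\big(1,(e^{r(x)}\delta L)^3\big). \]
This holds trivially if $r(x)>L$. We integrate over $x\in X$, using \eqref{eq:unfold}, \eqref{eq:conc} and $2+\eta<3$, and obtain
\[ \vol\{u<\bar u-1\}\le C\big(\delta^3+(\delta L)^{2+\eta}\big)V\le C\delta^{2+\eta/2}V. \]
This proves the proposition. \qed

\section{Proof of Proposition \ref{prop:degree}}\label{sec:degree}

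We cut $Y$ down to a finite set of points. We then show that the holomorphic functions of least norm with given values at these points are concentrated on a set of small volume. This bounds the number of points.

Put $u_0=\alpha\log|\Phi|^2$ and $u^t=u_0(\cdot,t)-\delta\varphi$. Each $u^t$ satisfies the hypotheses of Proposition \ref{prop:sublevel}. The function $t\mapsto\overline{u^t}$ is subharmonic, since an integral of logarithmically subharmonic functions is logarithmically subharmonic. Its difference with $l\log(1+|t|^2)$ extends continuously to $\bP^1$. Smoothing this difference by convolution on $SU(2)$, we obtain a smooth subharmonic function $\tau$ on $\bC$ with $|\tau(t)-\overline{u^t}|\le1$. Put
\[ w=u_0-\delta\varphi-\tau,\qquad E=\{|w|>2\}\subset\fH_2\times\bC. \]
The function $w$ is $\Gamma$-invariant and bounded above, and $w=-\infty$ on $\Sigma$. By Proposition \ref{prop:sublevel}, each slice $E_t$ satisfies
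\begin{equation}\label{eq:slice}
\vol(\Gamma\backslash E_t)\le C\delta^{2+\eta/2}V.
\end{equation}

Let $\Gamma'\subset\Gamma$ be a neat normal subgroup of finite index, and let $n$ be the degree of $X'=\Gamma'\backslash\fH_2$ over $X$. The set $\Gamma'\backslash\Sigma$ is the zero set of a multiplier ideal on $X'\times\bC$, so it is algebraic. Put $b=\lceil l\rceil+12$, and let $\kappa$ be as in subsection \ref{subsec:threefolds}.

Write $e=\dim Y$, and choose general sections $g_1,\dots,g_e$ of $\kappa\lambda+bH$ on $X'^*\times\bP^1$. This bundle is ample and base point free, and the covering is unramified over the generic point of $Y$. By Bertini's theorem, the $g_i$ cut the inverse image of $Y$ in $n(\kappa\lambda+bH)^e\cdot Y$ distinct points. These points lie in $X'\times\bC$, and on no component of $\Gamma'\backslash\Sigma$ other than those above $Y$. Let $\Lambda\subset\Sigma$ be their inverse image. Then
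\begin{equation}\label{eq:count}
\#(\Gamma'\backslash\Lambda)\ge n\,\big(\lambda+(l+1)H\big)^e\cdot Y.
\end{equation}

Let $\cH$ be the Hilbert space of holomorphic functions on $\fH_2\times\bC$ with
\[ \|f\|^2=\int|f|^2e^{-\Psi_0}<\infty,\qquad\Psi_0=(4\kappa+5)\varphi+2\tau+(4b+3)\log(1+|t|^2). \]
The group $\Gamma'$ acts unitarily on $\cH$, with weight $4\kappa+5$. The space $\cH$ is the tensor product of a fixed $G$-invariant Bergman space and a space of polynomials in $t$ of dimension at most $C(l+1)$. Hence every orthonormal family $(f_i)$ in $\cH$ satisfies
\begin{equation}\label{eq:bergman}
\sum_i|f_i(Z,t)|^2e^{-\Psi_0}\le B_0(t),\qquad\text{where }\int_{\bC}B_0\le C(l+1).
\end{equation}

\begin{lemma}\label{lem:interpolation}
For each $x\in\Lambda$, there is $f\in\cH$ which equals $1$ at $x$ and vanishes at the other points of $\Lambda$.
\end{lemma}

\begin{proof}
Let $(s_j)$ be an orthonormal basis of the holomorphic functions with
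\[ \int|s|^2e^{-u_0-(\kappa-\delta)\varphi}(1+|t|^2)^{-12}<\infty, \]
and put $Q=\sum|s_j|^2$. By (P2), applied in the bounded model, the zero set of $Q$ is exactly $\Sigma$. The function $Qe^{-\kappa\varphi}$ is $\Gamma$-invariant. Since $u^t-l\log(1+|t|^2)$ is bounded above, comparison of Bergman kernels shows that $Qe^{-\kappa\varphi}(1+|t|^2)^{-b}$ is bounded.

Put $R=Q+\sum|g_i|^2$. It is smooth, and every point of $\Lambda$ is an isolated zero of $R$. Choose a cusp form $F$ for $\Gamma'$, of some weight $k'$, which does not vanish at $x$. Put
\[ \Psi_1=4\log R+\frac1{k'}\log|F|^2+4\varphi+3\log(1+|t|^2). \]
Then $\Psi_1-3\varphi$ is strictly plurisubharmonic. Since the dimension is four, $e^{-\Psi_1}$ is not integrable near any point of $\Lambda$. Moreover $\Psi_1-\Psi_0$ is bounded above, because the coefficients of $g_i^{4k'}F$ are cusp forms and $\tau$ is bounded below.

Let $\chi$ be a smooth function which equals $1$ near $x$ and has sufficiently small support. By (P1), $\bar\partial s=\bar\partial\chi$ has a solution with $\int|s|^2e^{-\Psi_1}<\infty$. It vanishes on $\Lambda$, and we take $f=\chi-s$.
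\end{proof}

We introduce a second invariant norm on $\cH$ by
\[ \|f\|_*^2=\int|f|^2(1+e^w)^{-2}e^{-\Psi_0}. \]
It defines the same topology as the first, because $w$ is bounded above. Let $\cE$ be the orthogonal complement, with respect to $\|\cdot\|_*$, of the functions vanishing on $\Lambda$.

\begin{lemma}\label{lem:localization}
There is an absolute constant $C$ such that $\|f\|^2\le C\int_E|f|^2e^{-\Psi_0}$ for all $f\in\cE$.
\end{lemma}

\begin{proof}
We use the cut-off argument familiar from $L^2$ extension theorems. Put $\beta=\delta\varphi+\tau$ and
\[ \Psi_2=\Psi_0+w+\log(1+e^w)=(\Psi_0-2\beta)+u_0+\log(e^{u_0}+e^\beta). \]
The second expression shows that $\Psi_2-3\varphi$ is plurisubharmonic. It also shows that, away from the zeros of $\Phi$,
\[ i\partial\bar\partial(\Psi_2-3\varphi)\ge\frac{e^w}{(1+e^w)^2}\,i\partial w\wedge\bar\partial w. \]
Fix a smooth function $\chi:\bR\to[0,1]$ which equals $1$ on $(-\infty,-4]$ and $0$ on $[-3,\infty)$. By (P1), the equation $\bar\partial s=f\chi'(w)\bar\partial w$ has a solution with
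\[ \|s\|_*^2\le\int|s|^2e^{-\Psi_2}\le C\int_{-4\le w\le-3}|f|^2e^{-\Psi_0}. \]
Near $\Sigma$ the function $s$ is holomorphic. It vanishes on $\Sigma$, since $e^{-u_0}$ is not integrable there. Hence $\chi(w)f-s$ belongs to $\cH$ and agrees with $f$ on $\Lambda$. As $f\in\cE$, we get
\[ \|f\|_*^2\le\|\chi(w)f-s\|_*^2\le C\int_E|f|^2e^{-\Psi_0}. \]
Finally, $\|f\|^2\le(1+e^2)^2\|f\|_*^2+\int_{w>2}|f|^2e^{-\Psi_0}$, and $\{w>2\}\subset E$.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:degree}.}
Give $\cE$ the norm $\|\cdot\|$, and give $\ell^2(\Lambda)$ the weights $e^{-\Psi_0}$. Restriction $\cE\to\ell^2(\Lambda)$ is $\Gamma'$-equivariant. It is bounded, since $\Lambda$ is a finite union of free orbits of a discrete group. Its image is dense by Lemma \ref{lem:interpolation}.

The polar decomposition of its adjoint therefore gives an equivariant isometry $\ell^2(\Lambda)\to\cE$. We obtain an orthonormal family $(f_x)_{x\in\Lambda}$ in $\cE$ such that $\Gamma'$ permutes the functions $|f_x|^2e^{-\Psi_0}$ as it permutes $\Lambda$. By Lemma \ref{lem:localization}, unfolding, \eqref{eq:bergman} and \eqref{eq:slice},
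\begin{align*}
\#(\Gamma'\backslash\Lambda)&\le C\sum_{x\in\Gamma'\backslash\Lambda}\int_E|f_x|^2e^{-\Psi_0}
=C\int_{\Gamma'\backslash E}\sum_{x\in\Lambda}|f_x|^2e^{-\Psi_0}\\
&\le Cn\int_{\bC}\vol(\Gamma\backslash E_t)B_0(t)\le Cn(l+1)\delta^{2+\eta/2}V.
\end{align*}
Comparison with \eqref{eq:count} proves the proposition. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The upper bound is \eqref{eq:upper}. By Proposition \ref{prop:nonsplit}, it suffices to prove the lower bounds for a concentrated family.

The Hilbert scheme of $X^*$ has countably many components. So there is a countable union of proper subvarieties outside which every irreducible subvariety through a point belongs to a family covering $X^*$. We add the boundary and the ramified points to this union, and call the remaining points very general.

\begin{lemma}\label{lem:conditions}
Let $\cY\to T$ be a smooth projective morphism with connected fibres over a smooth variety of dimension $r$. Let $q$ be a dominant generically finite morphism from $\cY$ to $X^*$ or to $X^*\times\bP^1$, and let $\mathcal L$ be a line bundle on the target. For a general fibre $\cY_0$ and any $m\ge1$, there are at most $m^rh^0(\cY_0,q^*\mathcal L)$ linear conditions which force a section $\Phi$ of $\mathcal L$ to have multiplicity at least $m$ at a general point of $q(\cY_0)$. Near such a point, $|\Phi|^{-8/m}$ is not integrable.
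\end{lemma}

\begin{proof}
The normal bundle of $\cY_0$ is trivial. So vanishing of $q^*\Phi$ to order $m$ along $\cY_0$ imposes at most $\binom{m+r-1}{r}h^0(\cY_0,q^*\mathcal L)$ conditions, and $\binom{m+r-1}{r}\le m^r$. At a general point of $\cY_0$, the map $q$ is a local isomorphism. The last assertion holds because the dimension is at most four.
\end{proof}

In what follows, $k$ is chosen after $\Gamma$ and the family. It is large and sufficiently divisible, so that $\dim S_k(\Gamma)>Vk^3/7$. We apply Proposition \ref{prop:degree} with $\alpha=4/m$.

\begin{lemma}\label{lem:subvarieties}
There is $c_1>0$, depending only on the family $\cF$, such that every irreducible curve or surface $Y\subset X^*$ through a very general point has $\lambda^{\dim Y}\cdot Y\ge c_1V$.
\end{lemma}

\begin{proof}
Put $e=\dim Y$, $r=3-e$ and $M=\lambda^e\cdot Y$. Take a covering family containing $Y$. After cutting down its base, resolving singularities and shrinking the base, we are in the situation of Lemma \ref{lem:conditions}, with $q$ birational on the fibres. We may replace $Y$ by a very general member, which has the same degree and passes through a very general point.

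For large $k$ we have $h^0(\cY_0,kq^*\lambda)\le2k^eM$. Put
\[ m=\big\lfloor k\,(V/15M)^{1/r}\big\rfloor. \]
The number of conditions is at most $2Vk^3/15<\dim S_k(\Gamma)$. So some non-zero cusp form $\Phi$ satisfies them. Here $\delta=4k/m$ satisfies $\delta^r\le CM/V$.

Suppose that $M/V$ is small. We regard $\Phi$ as a polynomial of degree zero in $t$. Proposition \ref{prop:degree}, applied to a component containing $Y\times\bP^1$, gives a proper irreducible subvariety $Y'\supset Y$ of $X^*$ with
\[ \lambda^{\dim Y'}\cdot Y'\le C\delta^{2+\eta/2}V\le C\delta^{\eta/2}M<M. \]
We have used $r\le2$. In particular $Y'\ne Y$. If $Y$ is a surface, this is impossible, which proves the lemma for surfaces. If $Y$ is a curve, then $Y'$ is a surface of degree less than $M$ through a very general point. This contradicts the case just proved.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main}.}
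The assertion on subvarieties follows from Lemma \ref{lem:subvarieties} and $\lambda^3=V$. Put $d=\cg(X)$. There is a two-parameter family of smooth curves dominating $X^*$, birationally on each member, with a morphism $f$ to $\bP^1$ of degree $d$ on each member. We add a third parameter $s\in\bC$ by replacing $f$ with $f+s$. The resulting family dominates $X^*\times\bP^1$, so Lemma \ref{lem:conditions} applies with $r=3$.

Let $Y_0\subset X^*\times\bP^1$ be the image of a very general member. It contains a point $(x,t_0)$ with $x$ very general. We have $H\cdot Y_0=d$, and $M=\lambda\cdot Y_0\ge c_1V$ by Lemma \ref{lem:subvarieties}. Put
\[ N=\lceil kM/d\rceil,\qquad m=\big\lfloor k\,(V/15d)^{1/3}\big\rfloor. \]
On the normalization of $Y_0$, the bundle $k\lambda+NH$ has at most $kM+Nd+1\le2(N+1)d$ independent sections. So the number of conditions is at most
\[ 2m^3(N+1)d<(N+1)\dim S_k(\Gamma). \]
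Hence some non-zero $\Phi\in S_k(\Gamma)[t]$ of degree at most $N$ has multiplicity at least $m$ along $Y_0$. We divide $\Phi$ by any factors depending only on $t$. This does not change the multiplicity, since $Y_0$ dominates $\bP^1$. The numbers in Proposition \ref{prop:degree} now satisfy
\begin{equation}\label{eq:final}
\delta^3V\le Cd,\qquad l+1\le\delta M/d+2.
\end{equation}

Suppose that $d/V$ is small, so that $\delta$ is small. Let $Y\supset Y_0$ be a component as in Proposition \ref{prop:degree}, and put $e=\dim Y\le3$.

If $e\ge2$, that proposition gives $\lambda^{e-1}\cdot H\cdot Y\le C\delta^2V$. The fibre of $Y$ over $t_0$ then has a component through $x$ which is a curve or a surface of degree at most $C\delta^2V$. This contradicts Lemma \ref{lem:subvarieties}.

Therefore $Y=Y_0$. By Proposition \ref{prop:degree}, \eqref{eq:final} and $V\le M/c_1$,
\[ M\le C\Big(\frac{\delta M}d+2\Big)\delta^{2+\eta/2}V\le C'\delta^{\eta/2}M. \]
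This is impossible for small $\delta$. Hence $d\ge cV$, where $c>0$ depends only on the family, and Theorem \ref{thm:main} is proved. \qed

\begin{thebibliography}{AGIKMS}

\bibitem[Abr96]{Abr96} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), 1005--1011.

\bibitem[ABL1]{ABL1} D. Agostini, I. Barros and K.-W. Lai, \emph{On the irrationality of moduli spaces of K3 surfaces}, arXiv:2011.11025.

\bibitem[ABL2]{ABL2} D. Agostini, I. Barros and K.-W. Lai, \emph{On the irrationality of moduli spaces of projective hyperk\"ahler manifolds}, arXiv:2307.07391.

\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, preprint, 2024.

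\bibitem[BDELU]{BDELU} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld and B. Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. 153 (2017), 2368--2393.

\bibitem[Bor99]{Bor99} L. Borisov, \emph{A finiteness theorem for subgroups of $Sp(4,\bZ)$}, J. Math. Sci. 94 (1999), 1073--1099.

\bibitem[Bru]{Bru} Y. Brunebarbe, \emph{Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures}, arXiv:2007.12965.

\bibitem[Dem82]{Dem82} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457--511.

\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995), 193--219.

\bibitem[FG23]{FG23} M. Fr\k{a}czyk and T. Gelander, \emph{Infinite volume and infinite injectivity radius}, Ann. of Math. 197 (2023), 389--421.

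\bibitem[Fuj09]{Fuj09} O. Fujino, \emph{Effective base point free theorem for log canonical pairs---Koll\'ar type theorem}, Tohoku Math. J. 61 (2009), 475--481.

\bibitem[HMX14]{HMX14} C. Hacon, J. McKernan and C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014), 523--571.

\bibitem[HD26]{HD26} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[Has84]{Has84} K. Hashimoto, \emph{The dimension of the spaces of cusp forms on Siegel upper half-plane of degree two. II. The $\bQ$-rank one case}, Math. Ann. 266 (1984), 539--559.

\bibitem[H\"or90]{Hor90} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, third edition, North-Holland, 1990.

\bibitem[H\"or94]{Hor94} L. H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.

\bibitem[Ish24]{Ish24} H. Ishimoto, \emph{The endoscopic classification of representations of non-quasi-split odd special orthogonal groups}, arXiv:2301.12143.

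\bibitem[Kit]{Kit} H. Kitayama, \emph{On the graded ring of Siegel modular forms of degree two with respect to a non-split symplectic group}, arXiv preprint, 2010.

\bibitem[Kit11]{Kit11} H. Kitayama, \emph{An explicit dimension formula for Siegel cusp forms with respect to the non-split symplectic groups}, J. Math. Soc. Japan 63 (2011), 1263--1310.

\bibitem[LR05]{LR05} E. Lapid and S. Rallis, \emph{On the local factors of representations of classical groups}, in: Automorphic representations, $L$-functions and applications: progress and prospects, de Gruyter, 2005, 309--359.

\bibitem[LY82]{LY82} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982), 269--291.

\bibitem[MS04]{MS04} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $GL_n$}, Geom. Funct. Anal. 14 (2004), 58--93.

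\bibitem[Mum77]{Mum77} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977), 239--272.

\bibitem[NZ02]{NZ02} A. Nevo and R. J. Zimmer, \emph{A structure theorem for actions of semisimple Lie groups}, Ann. of Math. 156 (2002), 565--594.

\bibitem[Zog87]{Zog87} P. Zograf, \emph{Small eigenvalues of automorphic Laplacians in spaces of parabolic forms}, J. Soviet Math. 36 (1987), 106--114.

\end{thebibliography}

\end{document}
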